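\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$Q.E.D.$}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\title[The ideal of tensors of border rank four]
{The ideal of tensors of border rank four:\\
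a proof of the salmon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the prime ideal of the fourth secant variety of
$\PP^3\times\PP^3\times\PP^3$ over $\CC$. It is generated by
Strassen's equations of degrees 5 and 9 and by the Landsberg--Manivel
equations of degree 6. This is the ideal-theoretic salmon conjecture.
We also prove that the variety is projectively normal.

The main tool is a vanishing theorem on a variety with trivial
canonical class, which parametrizes ordered decompositions of tensors.
The cases it leaves open are treated on the space of complete
collineations of the plane.
\end{abstract}

\maketitle

\section*{Introduction}

One reason to study tensors of border rank four comes from
phylogenetics. The equations of the general Markov model of DNA
evolution on any trivalent tree are determined by those of the tree
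with three leaves (cf.\ \cite{AR}, \cite{DK}), and the model of that
tree is the secant variety $\sigma_4$ of $\PP^3\times\PP^3\times\PP^3$.
In 2007 Allman offered a salmon for generators of its ideal
(cf.\ \cite{Stu}).

Let $A,B,C$ be complex vector spaces of dimension 4. Three modules of
polynomials in $\Sym(A\ot B\ot C)$ are known to vanish on $\sigma_4$:
\begin{align*}
M_5&=S_{2111}A\ot S_{2111}B\ot S_{311}C\ \oplus\ \text{its two permutations},\\
M_6&=S_{3111}A\ot S_{222}B\ot S_{222}C\ \oplus\ \text{its two permutations},\\
M_9&=S_{333}A\ot S_{333}B\ot S_{333}C .
\end{align*}
The first and the third are due to Strassen \cite{St}, the second to
Landsberg and Manivel \cite{LM}. If $X_0,X_1,X_2$ are parallel slices
of a tensor, the entries of
$X_1\,\mathrm{adj}(X_0)X_2-X_2\,\mathrm{adj}(X_0)X_1$ span $M_5$.
The {\bf salmon conjecture}, in the form given by Bates and Oeding
\cite{BO}, says that these modules generate the ideal.

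Friedland \cite{Fr} found set-theoretic equations for $\sigma_4$, and
Friedland and Gross \cite{FG} proved the set-theoretic version of the
conjecture. The prime ideal was known for border rank three \cite{LW}
and, by a computer calculation, for border rank four in the format
$3\times3\times4$ \cite{Oe}. Recently Jagie{\l}{\l}a and Jelisiejew
\cite{JJ2} showed that the normalization of $\sigma_4$ is
arithmetically Gorenstein and has rational singularities. Normality
remained open, and so did the conjecture, even scheme-theoretically.
Our purpose is to prove the following.

\medskip\noindent
{\bf Main Theorem.} {\em The prime ideal of
$\sigma_4(\PP^3\times\PP^3\times\PP^3)$ is minimally generated by the
$1728$ quintics $M_5$, the $3000$ sextics $M_6$ and the $8000$ nonics
$M_9$. Moreover $\sigma_4$ is projectively normal.

For $A,B,C$ of arbitrary dimensions, the ideal of the tensors of border
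rank at most four is generated by $M_5,M_6,M_9$ and the $5\times5$
minors of the three flattenings.}
\medskip

An irreducible module of equations is indexed by three partitions, and
we sort the modules by the lengths of the three fourth rows. When these
are not too small, the obstruction to expressing an equation through
equations of lower degree lies in the first cohomology of a vector
bundle. We filter this bundle by direct images of line bundles from the
variety of ordered decompositions of $3\times3\times3$ tensors of rank
four. In section 1 we show that this variety has a terminal model with
trivial canonical class. In section 2 we show, by following a sequence
of flops, that on such a model the vanishing of $H^1$ can be tested on
the divisors of log discrepancy 2. Section 3 contains the applications
to vector bundles.

Short fourth rows are treated in section 4, by Bott's theorem. Section 5
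deals with the low degrees and with hooks, and section 6 concludes the
proof.

Our starting point is the concise secant variety of \cite{JJ2}. Ordering
the four summands is modelled on Haiman's isospectral Hilbert scheme
\cite{Ha}. The model of section 4 is a geometric form of Friedland's
symmetrization \cite{Fr}, to which we apply the Kempf--Weyman method
\cite{We}. The use of Euler's formula to recognize non-minimal equations
is familiar from \cite{EM}.

\section{Concise tensors and a covering with trivial canonical class}

Set $V=A\ot B\ot C$, $S=\Sym V$, $\fm=S_{>0}$ and
$G=GL(A)\times GL(B)\times GL(C)$. Let $X\subset V^\vee$ be the cone
over $\sigma_4$, let $I$ be its ideal, $R=S/I$, and let $\bar R$ be the
normalization of $R$. We fix bases, and denote by $A',B',C'$ the spans of
the first three basis vectors.

\begin{defn}
For dominant weights $\lambda,\mu,\nu$, the module
$S_\lambda A\ot S_\mu B\ot S_\nu C$ has {\bf type} $(\lambda,\mu,\nu)$
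and {\bf level} $(\lambda_4,\mu_4,\nu_4)$. It is {\bf polynomial} if its
level is nonnegative.
\end{defn}

Let $X^c\subset X$ be the open set of concise tensors, those whose three
flattenings have rank 4. We use the following results of \cite{JJ1} and
\cite{JJ2}.

\begin{thm}\label{JJ}
The variety $X^c$ is normal, and its singular locus has codimension $9$.
Up to permuting the factors it has eleven orbits. Each is represented by
the tensor $\cA\ot M\ot M^\vee\to\CC$ of a commutative subalgebra
$\cA\subset\End(M)$ with $\dim\cA=\dim M=4$.
\end{thm}

In five of these orbits $\cA$ is curvilinear and $M=\cA$. They form an
open set $X^0$. The other six are:
\begin{itemize}
\item[(s1)] $M=\cA=\CC\times\CC[x,y]/(x,y)^2$, of codimension 4;
\item[(s2)] $M=\cA=\CC[x,y]/(x^2,y^2)$, of codimension 4;
\item[(s3)] $\cA$ is spanned by $1$ and the block matrices
$\left(\begin{smallmatrix}0&N\\0&0\end{smallmatrix}\right)$ with $N$ a
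symmetric $2\times2$ matrix, of codimension 5;
\item[(d1)] the same with $N$ upper triangular, of codimension 6;
\item[(d2)] $M=\cA$ is $\CC[x,y]/(x^2,xy,y^3)$ or $\CC[x,y,z]/(x,y,z)^2$.
\end{itemize}
We call (s1), (s2), (s3) the {\bf special} orbits.

The stack $\cX=[X^0/G]$ parametrizes curvilinear schemes $\xi$ of length
4 with line bundles $L_A,L_B,L_C$ and an isomorphism
$L_A\ot L_B\ot L_C\cong\omega_\xi$. The tensor is the residue pairing.
The space $A$ descends to the bundle $E_A=H^0(\xi,L_A)$, and we set
$D_A=\det E_A$; similarly for $B$ and $C$.

Ordering the points of $\xi$ gives a smooth $\mathfrak S_4$-covering
$\wt\cX$. Locally $\xi=\{\prod(z-z_i)=0\}$, and the covering adjoins the
roots $z_i$. Let $\rho_{ij}$ be the divisor $z_i=z_j$, let
$\rho=\sum_{i<j}\rho_{ij}$, and let $a_i,b_i,c_i$ be the fibres of
$L_A,L_B,L_C$ at the $i$-th point. In additive notation,
\begin{equation}\label{rel}
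\begin{gathered}
a_i+b_i+c_i=\sum_{j\neq i}\rho_{ij},\qquad D_A=\sum a_i-\rho,\\
D_A+D_B=-\sum c_i,\qquad D_A+D_B+D_C=-\rho .
\end{gathered}
\end{equation}
For $x\in\{a,b,c\}$ we put $x_{ij}=x_i+x_j-\rho_{ij}$.

Let $\fM$ be the total space over $\cX$ of
$\Hom(A',E_A)\oplus\Hom(B',E_B)\oplus\Hom(C',E_C)$, and $\wt\fM$ its
pull back to $\wt\cX$. A point of $\wt\fM$ with $\xi$ reduced is a
$3\times3\times3$ tensor written as an ordered sum of four decomposable
tensors.

\begin{rem}\label{level}
Let $F$ be a $G$-equivariant bundle on $X^0$. The multiplicity space of
the type $(\lambda,\mu,\nu)$ in $H^i(X^0,F)$ is
$H^i(\cX,F\ot S_\lambda E_A^\vee\ot S_\mu E_B^\vee\ot S_\nu E_C^\vee)$.
By Cauchy's formula, the multiplicity spaces of level $(k,l,m)$ are
exactly those of
$$H^i\bigl(\fM,F(-kD_A-lD_B-mD_C)\bigr).$$
\end{rem}

We now recall the concise secant variety of \cite{JJ2}. In the same total
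space, taken over $[X^c/G]$, let $Z$ be the open set where
$B'\ot C'\to E_A^\vee$ and $E_A\ot C'\to E_B^\vee$ are surjective. A point
of $Z$ is obtained from a $3\times3\times3$ tensor by choosing, in each
direction in turn, a 4-dimensional space containing the slices. Hence $Z$
is a variety, projective over $(A'\ot B'\ot C')^\vee$ and smooth over
$[X^c/G]$. Let $\wt Z$ be its normalization in the
$\mathfrak S_4$-covering, and $U=\wt Z\cap\wt\fM$. The generic points of
the preimages in $\wt Z$ of the special orbits will be called
{\bf special points}.

Evaluating $A',B',C'$ at one or two points of $\xi$ and taking minors gives
sections of $x_i$ and $x_{ij}$. The maximal minors of
$B'\ot C'\to E_A^\vee$ give sections of $-D_A$. We call all these sections
{\bf standard}.

\begin{lem}\label{sections}
On $\wt\fM$, the standard sections of $x_i,-D_A,-D_B,-D_C$ have base loci
of codimension at least $3$. Those of $x_{ij}$ cut out an irreducible
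reduced locus of codimension $2$, and these eighteen loci are distinct.
No special point is a base point of $-D_A,-D_B,-D_C$. Finally, each $x_i$
is big on $\wt Z$.
\end{lem}

\begin{proof}
The base loci of $x_i$ and $x_{ij}$ are the degeneracy loci of generic
$3\times1$ and $3\times2$ matrices.

Suppose that $B',C'$ map onto hyperplanes of $E_B,E_C$. Such pairs of
hyperplanes depend on 6 parameters. We have a base point of $-D_A$ when a
nonzero matrix in $E_A\subset(E_B\ot E_C)^\vee$ vanishes on $B'\ot C'$.
A matrix of rank 1 does so for $\infty^3$ pairs, one of rank 2 for
$\infty^1$ pairs, and one of higher rank for none. For a concise tensor not
all matrices have rank 1, so the general pair is not a base point. For a
tensor in $X^0$ there are finitely many matrices of rank 1 up to scalars,
and the general matrix has rank 4. So the bad pairs have codimension at
least 3. The locus where $B'$ or $C'$ does not inject has codimension 2.
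Its generic points are not base points, since four general points of
$\PP^1\times\PP^2$ are linearly independent.

For the last assertion, take a general sum
$\sum\alpha_i\ot\beta_i\ot\gamma_i$ and suppose that the tensor and
$[\alpha_4]$ are known. Modulo $\alpha_4$ we have a pencil of $3\times3$
matrices, which determines $[\beta_i],[\gamma_i]$ for $i\le3$ up to order.
In these bases the off-diagonal entries of the slices determine
$[\beta_4\ot\gamma_4]$. So the standard sections of $a_4$ define a
generically finite map on the general fibre.
\end{proof}

In particular $\wt\fM\setminus U$ has codimension at least 2. Repeating the
construction of $Z$ with $A,B,C$ in place of $A',B',C'$ gives a normal
variety, projective and birational over $X$. Cauchy's formula then shows that
\begin{equation}\label{poly}
\bar R\ \text{ is the polynomial part of }\ \cR:=H^0(X^0,\cO).
\end{equation}

\begin{rem}\label{planes}
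Consider the locus in $\fM$ where two of the four vectors in ${C'}^\vee$
are proportional. The two corresponding summands add up to
$\gamma\ot\mathrm{id}_{\CC^2}$. Their decomposition varies with the algebra
$\CC[x]\subset\End(\CC^2)$, where $x\in\PP(\mathfrak{sl}_2)$. Hence a
complete plane passes through the general point of this locus. On the
plane $E_A$ and $E_B$ are trivial, the two points contribute
$\cO\oplus\cO(-1)$ to $E_C$, and $C'$ maps onto the summand $\cO$.
Therefore $D_C=\cO(-1)$, and the conormal bundle of the locus is
$\cO(1)^{2}$.
\end{rem}

We next describe $\wt Z$ at the special points. Divisor classes on the cone
over $(\PP^1)^r$ are vectors in $\mathbb Z^r$, modulo the sum
$e_1+\dots+e_r$ of the basis vectors.

\begin{lem}\label{cones}
At a special point, $\wt Z$ is smoothly equivalent to the vertex of the cone
over $(\PP^1)^r$. The lowest order term of a general standard section has
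the following multidegree.
\begin{enumerate}
\item In cases {\rm(s1)} and {\rm(s3)} the factors $\PP^1$ are indexed by
the set $\Theta$ of colliding points, and $r=3$, respectively $r=4$. Each
letter $x\in\{a,b,c\}$ has an integer $k$. The three integers are a
permutation of $(1,0,0)$, respectively of $(1,1,0)$. The multidegree of
$x_i$ is $ke_i$ for $i\in\Theta$, and $0$ otherwise. For $i,j\in\Theta$,
that of $x_{ij}$ is $0$ if $k=1$, and
$\sum_{h\in\Theta\setminus\{i,j\}}e_h$ if $k=0$. For $j\notin\Theta$, that
of $x_{ij}$ equals that of $x_i$.
\item In case {\rm(s2)} we have $r=3$, and the factors are indexed by the
pairings $12|34$, $13|24$, $14|23$. The multidegree of $x_i$ is $0$. That
of $x_{ij}$ is the basis vector of the pairing containing $ij$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a binary form $f$ of degree $r$, let $N_k$ be the hypercohomology of
$f\colon\cO_{\PP^1}(k-r)\to\cO_{\PP^1}(k)$. Then $N_0$ is an algebra of rank
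$r$, and the $N_k$ are modules over it, even for $f=0$ (cf.\ \cite{Wo}).
For $k_A+k_B+k_C=r-2$ we get a family of tensors
$$N_{k_A}\ot N_{k_B}\ot N_{k_C}\to N_{r-2}\to H^1(\cO(-2)).$$
At $f=0$ this is (s3) or, after adding a simple point, (s1).

The structure constants of $N_0$ are linear in $f$ and give a nontrivial
first order deformation. So the $SL_2$-equivariant map from $S^r\CC^2$ to
the normal space of the orbit is nonzero. It is then an isomorphism, both
spaces having dimension $r+1$. Thus the family is a transversal slice.

Its Galois covering is the cone of products $\ell_1\ot\dots\ot\ell_r$ of
linear forms, and $\rho_{ij}=\{\ell_i\wedge\ell_j=0\}$. Evaluation at the
$i$-th root has multidegree $ke_i$ on $H^0(\cO(k))\subset N_k$, and
$ke_i+\sum e_h$ on a homogeneous complement. Taking $2\times2$ minors and
dividing by $\ell_i\wedge\ell_j$ gives the assertion.

(2) A slice is the versal deformation $x^2=\alpha y+\beta$,
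$y^2=\gamma x+\delta$. Its four points are $\pm w_1\pm w_2\pm w_3$, with an
even number of minus signs, where $w_1=(u_1v_2v_3,\,v_1u_2u_3)$ and
cyclically. This identifies the Galois covering with the cone over
$(\PP^1)^3$, with coordinates $(u_h,v_h)$. The assertion follows from
$w_2\pm w_3=(u_2v_3\pm u_3v_2)\,(v_1,\pm u_1)$.
\end{proof}

We write $\mathrm a(v)$ for the log discrepancy of a divisorial valuation $v$.

\begin{prop}\label{CY}
The variety $\wt Z$ is terminal and $K_{\wt Z}\sim0$. Every $v$ with
$\mathrm a(v)=2$ is obtained by blowing up either a codimension $2$
subvariety of $U$ or a special point.
\end{prop}

\begin{proof}
The stack of curvilinear schemes has canonical divisor $-\Delta$, where
$\Delta$ is the discriminant, which pulls back to $2\rho$. Each of the two
free line bundles contributes $\det H^0(\cO_\xi)=-\rho$. So $K_\cX=-4\rho$,
and $K_\fM=-4\rho-3(D_A+D_B+D_C)=-\rho$. Hurwitz's formula gives
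$K_{\wt Z}\sim0$.

On the smooth set $U$ the assertion is clear. The blow up of the cone over
$(\PP^1)^r$ is smooth, and its exceptional divisor has log discrepancy 2.
This settles the special orbits. It remains to show that $\mathrm a(v)\ge3$
over (d2) and (d1). This may be checked on any smooth chart.

\smallskip
{\em Case {\rm(d2)}.} We use the open set of the Hilbert scheme of four
points in $\CC^3$ where $1,x_1,x_2,x_3$ is a basis of $\cO_\xi$. On its
Galois covering the canonical sheaf is generated by $\Omega=dx/\delta^2$.
Here $dx$ is the volume form of $(\CC^3)^4$ and $\delta$ is the determinant
of the four points.

Translate the first point to the origin, and perform Gaussian elimination
over the valuation ring of $v$, permuting the $x_i$ if necessary. We get a
basis $1,y_1,y_2,y_3$ with values
$$y_1=(0,u_1,p,q),\qquad y_2=(0,0,u_2,r),\qquad y_3=(0,0,0,u_3).$$
These six entries have positive valuation, because the limit algebra is
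local. Up to differentials of regular functions (the translation and the
three multipliers),
$$\Omega=\frac{du_1\,du_2\,du_3\,dp\,dq\,dr}{u_2u_3^2}.$$
The structure constants $\gamma=(q-p)r/u_3$ and $\varepsilon=r(r-u_2)/u_3$
are regular, since $(y_1-p)y_2=\gamma y_3$ and
$(y_2-u_2)y_2=\varepsilon y_3$.

If $\Omega$ is $g$ times a product of logarithmic differentials, then
$\mathrm a(v)\ge v(g)$. With the coordinates $u_1,u_2,u_3,p,q-p,r$ we get
$g=u_1p\gamma$. So we are done if $v(\gamma)>0$.

Otherwise $y_1y_2\neq0$ in the limit algebra. The multiplication on its
cotangent space is a quadratic form of rank one, so $v(\varepsilon)=0$.
Replace $y_1$ by $y_1'=y_1-ty_2=(0,u_1,p',p')$, where
$t=\gamma/\varepsilon$. With the coordinates $p',p'-u_1,u_2,u_3,r,t$ we get
$g=\pm\varepsilon t\,p'(p'-u_1)$. In the limit $y_1'y_2=0$, hence
${y_1'}^2=0$. So the coefficient of $y_3$ in $y_1'(y_1'-u_1)$ has positive
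valuation. This coefficient is $-\varepsilon p'(p'-u_1)/(u_2r)$. Therefore
$v(g)\geq3$.

\smallskip
{\em Case {\rm(d1)}.} Normalizing a slice to be the identity, we work with
commuting triples of block matrices
$\left(\begin{smallmatrix}P_i&N_i\\Y_i&Q_i\end{smallmatrix}\right)$ with
$N_1,N_2,N_3$ independent. The torus $\CC^*$ acts with weights $0,1,1,2$ on
$N,P,Q,Y$. By theorem \ref{JJ} the variety is smooth along the fixed locus.

There is no tangent vector of weight 2. Indeed, we may assume $N_1=1$. The
linearized equations then say that $Y_i=N_iY_1=Y_1N_i$ and
$[N_2,N_3]Y_1=0$. Since $[N_2,N_3]\neq0$, they force $Y_1=0$. Hence our
variety is a vector bundle over the fixed locus.

The union $W$ of (s3) and (d1) is smooth and $\CC^*$-stable, so it is a
subbundle, of corank 5. The equation of $\Delta$ has degree 6 on the fibres.
It has multiplicity 6 along $W$, because $W$ is swept out from the fixed
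locus by conjugation and addition of scalars. So $\Delta$ is pulled back
from the quotient bundle. The pair with boundary $\Delta/2$ is klt outside
$W$, by the previous cases.

Blow up $W$, with exceptional divisor $E$, and let $\Delta'$ be the strict
transform of $\Delta$. By homogeneity the pair with boundary $\Delta'/2+E$
is plt. The pull back of $K+\Delta/2$ is $(K+\Delta'/2+E)-2E$. For $v$
centred over (d1) this gives $\mathrm a(v)>2v(E)\ge2$, and $\mathrm a(v)$
is an integer.
\end{proof}

\section{A vanishing theorem for the first cohomology group}

\begin{thm}\label{van}
Let $Y$ be a terminal $\mathbb Q$-factorial variety with $K_Y\sim0$,
projective over an affine variety. Let $L$ be a big Weil divisor such that
$|L|$ has no fixed component. Assume that for each $v$ with $\mathrm a(v)=2$
there is $\Gamma\in|L|$ with $v(\Gamma)\le1$. Then $H^1(Y,\cO(L))=0$.
\end{thm}

\begin{proof}
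On such a variety $\cO(L)$ is Cohen--Macaulay (\cite[Corollary 5.25]{KM}).
Local cohomology then gives the following principle, for an open set $Y^0$
whose complement has codimension at least 2:
\begin{itemize}
\item[$(*)$] $H^1(Y,L)$ is the subspace of $H^1(Y^0,L)$ formed by the classes
which vanish on the punctured spectrum at each codimension 2 point of
$Y\setminus Y^0$.
\end{itemize}

Run a minimal model program with scaling for $K_Y+\epsilon\Gamma$, with
$\Gamma\in|L|$. It terminates by \cite[Corollary 1.4.2]{BCHM}. Since $|L|$
has no fixed component, all its steps are flops. They preserve the log
discrepancies and do not increase $v(\Gamma)$, so the hypotheses persist.
On the last model $L$ is nef and big, and $H^1$ vanishes by the
Kawamata--Viehweg theorem. It suffices therefore to show that $H^1(Y,L)$
injects into $H^1(Y^+,L^+)$ for a single flop $Y\dashrightarrow Y^+$.

Let $p\colon W\to Y$ and $q\colon W\to Y^+$ be a common resolution. Then
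$p^*L=q^*L^++F$, where $F\geq0$ is exceptional and $-F$ is $q$-nef. Let $y$
be a codimension 2 point of $Y^+$. It is a smooth point. Over its local ring,
$q$ is a sequence of point blow ups $W_y$ of a regular surface.

Write $F=\sum m_iE_i^*$ on $W_y$, in terms of the total transforms of the
exceptional curves. Since $-F$ is nef, the proximity inequalities give
$0\le m_i\le m_1$. The first blow up has log discrepancy 2, so $m_1\le1$.
Hence $F\le\sum E_i^*=K_{W/Y^+}$ on $W_y$.

A class in $H^1(Y,L)$ pulls back to $H^1(W,\lfloor p^*L\rfloor)$. Its
restriction to the punctured spectrum at $y$ therefore factors through
$H^1(W_y,q^*L^++K_{W/Y^+})=0$. By $(*)$ the class extends to $Y^+$.
\end{proof}

We shall apply the theorem to nine classes:
\begin{align*}
L_1&=a_1+b_2+c_{12}+c_3+c_4, & L_6&=a_{12}+b_{12}+c_{12}+c_3+c_4,\\
L_2&=c_2+c_3+c_4, & L_7&=2a_1+a_4+b_2+b_3+b_4+c_4,\\
L_3&=a_{13}+b_{23}+c_1+c_2+c_3, & L_8&=a_{12}+a_4+b_{23}+b_4+c_4,\\
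L_4&=a_1+b_2+c_1+c_2+2c_3+c_{34}, & L_9&=a_1+a_3+b_2+b_4,
\end{align*}
$$L_5=a_1+a_{12}+a_{13}+b_2+b_{12}+b_{23}+c_3+c_{12}.$$

\begin{cor}\label{nine}
Let $L=L_i-kD_A-lD_B-mD_C$ with $k,l,m\ge0$. If $i\neq5$, then
$H^1(\wt\fM,L)=0$. If $i=5$, a class in $H^1(\wt\fM,L)$ is zero as soon as
it vanishes on the punctured spectrum at every special point.
\end{cor}

\begin{proof}
The restriction to $H^1(U,L)$ is injective. Let $Y\to\wt Z$ be a small
$\mathbb Q$-factorial modification on which $L$ is relatively nef; it exists
by \cite{BCHM}. We check the hypotheses of theorem \ref{van}, taking for
$\Gamma$ products of standard sections.

By lemma \ref{sections}, $L$ is big and has no fixed component. No $x_{ij}$
is repeated in $L_i$. So a general $\Gamma$ has multiplicity at most 1 along
any given codimension 2 subvariety of $U$.

At a special point, let $d$ be the multidegree of the lowest order term of
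$\Gamma$, and let $d'\le d''$ be its two smallest entries. On the relatively
ample model, $L$ is generated by the sections of multidegree
$d-d'\sum e_h$. So the blow up of the vertex has $v(\Gamma)=d'$ on $Y$.
The group $H^1$ of the punctured spectrum is computed by
$\bigoplus_{n}H^1((\PP^1)^r,\cO(d+n\sum e_h))$, and vanishes if $d''-d'\le1$.

Lemma \ref{cones} gives the following vectors $d$. The three entries of a box
correspond to $a$, $b$ or $c$ being the letter whose integer $k$ differs from
the other two.
{\scriptsize
$$
\begin{array}{c|c|c|c|c|c|c}
&\text{(s1)},\ 123&\text{(s1)},\ 124&\text{(s1)},\ 134&\text{(s1)},\ 234
&\text{(s3)}&\text{(s2)}\\ \hline
L_1&101\ 011\ 001&101\ 011\ 001&100\ 000\ 111&000\ 100\ 111&0111\ 1011\ 1111&100\\
L_2&000\ 000\ 011&000\ 000\ 011&000\ 000\ 011&000\ 000\ 111&0111\ 0111\ 0000&000\\
L_3&100\ 010\ 221&100\ 010\ 110&000\ 011\ 111&011\ 000\ 111&1211\ 2111\ 0000&011\\
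L_4&100\ 010\ 113&100\ 010\ 111&200\ 100\ 120&100\ 200\ 120&1220\ 2120\ 2200&100\\
L_5&202\ 022\ 113&202\ 022\ 002&200\ 111\ 111&111\ 200\ 111&0222\ 2022\ 1111&311\\
L_6&002\ 002\ 003&002\ 002\ 003&100\ 100\ 111&100\ 100\ 111&0022\ 0022\ 0011&300\\
L_7&200\ 011\ 000&201\ 011\ 001&201\ 011\ 001&001\ 111\ 001&0112\ 2002\ 2112&000\\
L_8&100\ 001\ 101&001\ 012\ 002&101\ 011\ 001&102\ 001\ 002&0013\ 1003\ 0002&101\\
L_9&101\ 010\ 000&100\ 011\ 000&110\ 001\ 000&010\ 101\ 000&0101\ 1010\ 1111&000
\end{array}
$$}
We always have $d'\le1$. By proposition \ref{CY} and theorem \ref{van},
$H^1(Y,L)=0$.

By proposition \ref{CY} again, every codimension 2 point of $Y\setminus U$
lies over a special point. So by $(*)$ a class on $U$ which vanishes around
the special points extends to $Y$, and is zero. Outside the row of $L_5$ we
have $d''-d'\le1$, so every class vanishes around the special points.
\end{proof}

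\section{The kernel bundle of a flattening}

A concise tensor gives a surjection $A\ot B\to C^\vee$. We obtain a vector
bundle $Q$ of rank 12 on $X^c$:
\begin{equation}\label{Q}
0\to Q\to A\ot B\ot\cO\to C^\vee\ot\cO\to0 .
\end{equation}
On $\cX$ it consists of the sections of $L_A\boxtimes L_B$ on $\xi\times\xi$
which vanish on the diagonal. So it is the direct image of
$a_1+b_2-\rho_{12}$ from the covering on which the points 1 and 2 are marked.
The cohomology of an intermediate covering is a direct summand of that of the
Galois covering, so corollary \ref{nine} applies to it.

\begin{prop}\label{HQ}
\begin{enumerate}
\item $H^1(X^0,Q)$ vanishes in levels $\ge(1,1,0)$.
\item $H^1(X^0,S^2Q)$ vanishes in levels $\ge(1,1,1)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{rel} we have $a_1+b_2-\rho_{12}-D_A-D_B=L_1$. Apply remark
\ref{level} and corollary \ref{nine}.

(2) Locally on $\cX$, a section of $S^2Q$ is $(x-y)(x'-y')\,h(x,y;x',y')$.
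Here $h$ is a function on $\xi^4$, symmetric in the two pairs of variables.
It is determined by the values $h_{ij,kl}=h(z_i,z_j;z_k,z_l)$ with $i\ne j$,
$k\neq l$. These form six orbits under $\mathfrak S_4$. We filter $S^2Q$ by
the successive vanishing of these orbits, in the order of the table below.

If $h_{ij,kl}=0$ and $k'l'$ is obtained from $kl$ by the transposition $(pq)$,
then $h_{ij,k'l'}$ is divisible by $z_{pq}=z_p-z_q$. This gives the second
column. So each graded piece embeds in the module of those multiples of the
given factor which are invariant under the stabilizer of the indices. That
module is free over $\CC[z]^{\mathfrak S_4}$. The third column gives the
degrees of its generators, counting the factor $(x-y)(x'-y')$. We write
$[r]=1+t+\dots+t^{r-1}$.
$$
\begin{array}{c|c|l|c}
\text{value}&\text{factor}&\text{generators}&\text{class twisted by }\rho\\ \hline
h_{12,12}&1&t^2[3][4]&L_5\\
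h_{12,21}&z_{12}&t^4[3](1+t^2)&L_6-D_C\\
h_{12,13}&z_{23}&t^4[3][4]&L_7\\
h_{21,31}&z_{23}&t^4[3][4]&L_7,\ a\leftrightarrow b\\
h_{12,23}&z_{12}z_{13}z_{23}&t^5[2][3][4]&L_8\\
h_{12,34}&z_{13}z_{14}z_{23}z_{24}&t^6(1+t+3t^2+2t^3+3t^4+t^5+t^6)&L_9
\end{array}
$$
The generators of $Q$ are counted by $P(t)=t[3][4]$, and those of $S^2Q$ by
$\frac12(P(t)^2+P(t^2))$. The coefficients of this polynomial, in degrees 2
to 12, are
$$1,\ 2,\ 6,\ 9,\ 14,\ 14,\ 14,\ 9,\ 6,\ 2,\ 1 .$$
The sum of the third column has the same coefficients. Hence all six
embeddings are isomorphisms.

Thus the piece indexed by $(ij,kl)$ is a direct summand of the direct image
from $\wt\cX$ of $a_i+b_j+a_k+b_l-\rho_{ij}-\rho_{kl}$ minus the divisor of
the factor. Twisting by $-D_A-D_B-D_C=\rho$ and using \eqref{rel} gives the
last column.

Now take a class in $H^1$ of level $\geq(1,1,1)$. The bundle $S^2Q$ is defined
on all of $Z$, and $Z$ is smooth along the special orbits, which have
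codimension at least 4. So the class vanishes on the punctured spectra there.
By corollary \ref{nine} its image in the first piece is zero. The other five
pieces have no $H^1$.
\end{proof}

For tensors of format $4\times4\times3$ we need a different statement. Let
$X'=[(X^0\times\Hom(C',C))/GL(C)]$. It maps birationally to the variety of
such tensors of border rank at most four. The part of level $(k,l)$ of its
cohomology, with respect to $A$ and $B$, is computed on $\fM$ as in remark
\ref{level}. Let $X''\to X'$ be the covering on which the points 1 and 2 are
marked.

\begin{prop}\label{gen}
The evaluation map
$$A\ot B\ot S^2C'\ot H^0(X',\cO)\longrightarrow H^0(X'',a_1+b_2+c_3+c_4)$$
is surjective in levels $(k,l)\ge(1,1)$.
\end{prop}

\begin{proof}
Let $\cG=H^0(\xi_{34},L_C)$, where $\xi_{34}$ is the scheme residual to the
marked points. We factor the map into three steps. In each step we twist the
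kernel by $-D_A-D_B=\sum c_i$ and apply corollary \ref{nine}.

First, $E_A\ot E_B$ surjects onto the direct image of $a_1+b_2$. The kernel is
$H^0(\xi,L_A\ot L_B\ot\omega_\xi^{-1})$, the direct image of $-c_1$. This
gives $L_2$.

Second, consider $S^2C'\to S^2\cG$, tensored with $a_1+b_2$. The kernel is
$C'\ot(a_1+b_2-c_{34})$, which gives $L_3$. The cokernel is supported on the
locus of remark \ref{planes}, for the points 3 and 4. On the planes of that
remark it has a filtration with quotients $\cO(-1)$, $\cO(-2)$ and
$\cO(-2)\ot\cO(1)^2$. The classes $a_1,b_2,D_A,D_B$ are trivial there. So every
global section of the target lies in the image sheaf outside a closed set of
codimension at least 3. Removing that set changes neither $H^0$ nor $H^1$ of a
vector bundle. Hence the section lifts.

Third, $S^2\cG$ surjects onto the norm $c_3+c_4$. The kernel is the direct
image of $2c_3-\rho_{34}$. Tensored with $a_1+b_2$, this gives $L_4$.
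\end{proof}

\section{Tensors of format $4\times3\times3$ and complete collineations}

In this section we ignore twists by $\det B'$ and $\det C'$. They can be
recovered from the degree.

Let $\PP=\PP(\Hom(B',C'))$, with hyperplane class $h$, and let
$\Sigma\cong\PP^2\times\PP^2$ be the locus of maps of rank one. Let
$p\colon\wt\PP\to\PP$ be the blow up of $\Sigma$, with exceptional divisor $E$.
This is the space of complete collineations. It is symmetric in $B'$ and $C'$,
and the symmetry exchanges $h$ with $h'=2h-E$.

A point $\phi\in\PP$ maps $K_1=\Lambda^2B'(-h)$ to $B'\ot C'$. Along $\Sigma$
put $B_2=\ker\phi$, $C_2=\operatorname{coker}\phi$, $\cO(1,0)=B'/B_2$ and
$\cO(0,-1)=\operatorname{im}\phi$. There the kernel $\kappa$ and the image $J$
of $K_1\to B'\ot C'$, and the normal bundle $N$ of $\Sigma$, satisfy
$$\kappa=\cO(-2,-1),\quad J=B_2(0,-1),\quad \kappa\ot N=B_2\ot C_2,
\quad\det N=\cO(6,6).$$
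Consider the slice $\phi=\mathrm{diag}(1,\phi')$, with $\phi'$ a $2\times2$
matrix. On it the components of $\kappa\to B_2\ot C_2$ are the four entries of
$\phi'$. So on $\wt\PP$ the saturation of $K_1$ is a subbundle
$K\subset B'\ot C'$, and locally
\begin{equation}\label{split}
K=J\oplus\kappa(E).
\end{equation}
Symmetrically, $K$ is the saturation of $\Lambda^2C'(-h')$. We have
$\det K=-h-h'$.

Let $W=(B'\ot C')/K$. Let $Y$ be the Grassmann bundle over $\wt\PP$ with
tautological sequence $0\to\Pi\to W\to\cH\to0$, where $\Pi$ has rank 2.

\begin{lem}\label{model}
The variety $Y$ is isomorphic in codimension one to the total space $Y'$ of
$\Hom(B',E_B)\oplus\Hom(C',E_C)$ over $\cX$. Under this isomorphism
$$E_A^\vee=\cH,\qquad D_B=\det\Pi-h=h'-\det\cH,\qquad
D_C=\det\Pi-h'=h-\det\cH .$$
Moreover $E_B$ extends to a bundle on $Y$, with
$0\to B'\ot\cO\to E_B\to\cO(D_B)\to0$.
\end{lem}

\begin{proof}
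For $\phi$ invertible, $K$ cuts out the graph of a collineation in
$\PP^2\times\PP^2$, and $\Pi$ is a pencil of conics on it. Outside codimension
2 the base scheme $\xi$ of the pencil is curvilinear of length 4, and we get a
point of $Y'$.

Conversely, remove from $Y'$ the two irreducible divisors where three points
become collinear in one of the planes. Then $B'$ is the kernel of a functional
which generates $E_B^\vee$ over $\cO_\xi$. So $B'=\langle1,z,z^2\rangle$ in a
suitable trivialization, and the same holds for $C'$. Hence $\xi$ is a complete
intersection of two conics in both planes, and the two embeddings differ by a
unique collineation.

At a general point of a boundary divisor of $\wt\PP$, the graph breaks into a
cubic scroll and a plane. The pencil cuts three points on the scroll and one on
the plane. This is a general point of one of the two removed divisors, and it
determines the complete collineation. This proves the first assertion.

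The two maps to $K$ provide two syzygies, hence a complex
$$\cO(-2,-1)(-h)\oplus\cO(-1,-2)(-h')\to K(-1,-1)\to\cO$$
on $\wt\PP\times\PP^2\times\PP^2$. Outside codimension 2 in $\wt\PP$ it is the
Hilbert--Burch resolution of the graph. Tensor it with the Koszul complex of
$\Pi$ and with $\cO(1,0)$, and push it forward to $Y$. Only $\cO(1,0)$ and
$\det\Pi\ot\cO(-3,-3)(-h)$ have cohomology. This gives the sequence for $E_B$
and the formula for $D_B$. The formula for $D_C$ follows by symmetry.
\end{proof}

For a bundle $F$ on $Y$ put $M(F)=H^0(Y,F\ot\Sym(A\ot\cH))$. It is a module over
$S'=\Sym(A\ot B'\ot C')$. By lemma \ref{model} and \eqref{poly}:
\begin{itemize}
\item $M(\cO)$ is the ring $\bar R$ for the format $4\times3\times3$;
\item $M(E_B^\vee)$ is the part of degree one in the last $B$-slice of the ring
$\bar R$ for the format $4\times4\times3$;
\item $M(-lD_B-mD_C)$ is the part of $\cR$ of level $(\ge0,l,m)$ which has
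degrees $l$ and $m$ in the last $B$-slice and the last $C$-slice.
\end{itemize}

\begin{prop}\label{bott}
\begin{enumerate}
\item $M(\cO)$ is a quotient of $S'$. Its minimal relations consist of at most
one copy of each of the types $(3111,222,222)$ and $(333,333,333)$.
\item In degrees $\ge7$, the module $\Tor_1^{S'}(M(E_B^\vee),\CC)$ involves only
the Schur module $S_{333}A$.
\item $M(D_B-D_C)$ is generated in degree $4$, by two irreducible modules $u$
and $v$ of types
$$\bigl(1111,\,(3,2,0,-1),\,1111\bigr)\quad\text{and}\quad
\bigl(211,\,(2,2,1,-1),\,1111\bigr).$$
The module $M(D_B)$ is generated by the analogue of $v$ with $A$ and $C$
exchanged.
\item All types in $M(D_B+D_C)$ have $\lambda_4\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (4) holds because $S_\lambda\cH\ot(\det\cH)^{-2}$ has no sections on
the Grassmannian when $\lambda_4\le1$.

Let $Q_0=\ker(B'\ot C'\to\cH)$, an extension of $\Pi$ by $K$. By
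\cite[Theorem 5.1.2]{We} there is a minimal complex of free $S'$-modules whose
term of {\bf index} $i$ has, in degree $n$, the generators
$$H^{n-i}\bigl(Y,\Lambda^n(A\ot Q_0)\ot F\bigr).$$
If no term has negative index, this complex resolves $M(F)$.

The exterior power is filtered by the bundles
$S_{\sigma'}A\ot S_\sigma K\ot S_{\theta'}A\ot S_\theta\Pi$, where a prime
denotes the conjugate partition. Since $\dim A=4$, we have
$\sigma_1,\theta_1\le4$. Bott's theorem on the Grassmannian fibres therefore
leaves only the following cases. The last column is to be tensored with
$S_\sigma K$.
$$
\begin{array}{l|l|l}
F&\theta&\text{direct image of }S_\theta\Pi\ot F\\ \hline
\cO&\emptyset&\cO\\
D_C&(4)&\cO(h),\text{ in cohomological degree }4\\
D_B-D_C&\emptyset&\cO(h-E)\\
-D_B&(1^s),\ 0\le s\le2&\Lambda^{2-s}W^\vee(h)\\
-D_C&(1^s),\ 0\le s\le2&\Lambda^{4+s}W(-h)
\end{array}
$$

We now push forward by $p$, using \eqref{split}. This splitting is invariant
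under a Levi subgroup of the stabilizer of a point of $\Sigma$. So it determines
the composition factors of the homogeneous sheaves on $\Sigma$ which occur below.
Locally $S_\sigma K$ is a sum of terms $\kappa^j(jE)\ot S_\tau J$, with
$j+|\tau|=|\sigma|$ and $j,\tau_1\le4$.

For $m\ge0$ we have $p_*\cO(mE)=\cO$. For $m<0$ the quotient $\cO/p_*\cO(mE)$ has
factors $S^eN^\vee$, with $0\le e<-m$. The only higher direct image is $R^3p_*$,
with factors $\det N\ot S^eN$, $0\le e\le m-4$. So the cohomology is bounded by
three kinds of terms:
\begin{itemize}
\item[(a)] the cohomology on $\PP=\PP^8$, with $K_1$ in place of $K$;
\item[(b)] terms on $\Sigma$ coming from $m<0$, shifted by 1;
\item[(c)] terms on $\Sigma$ coming from $m\ge4$, shifted by 3.
\end{itemize}
Let $i_1,i_2$ denote the cohomological degrees on the two factors of $\Sigma$.
On the first factor, $S_yB_2(x)$ has $H^1$ exactly when $y_1\ge x+2$ and
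$y_2\le x+1$. It has $H^2$ exactly when $y_2\ge x+3$.

\smallskip
{\em The case $F=\cO$.} The terms (a) are $\sigma=\emptyset$, and $|\sigma|\ge9$
with index $|\sigma|-8$. The terms (c) are $S_\tau B_2(-2,2-|\tau|)$, for
$\sigma=(4,\tau)$, with index $1+|\tau|-i_1-i_2$. This index is at most 1 only
for $\tau=(1,1)$, where it equals 1 and gives the sextic type.

The relations of degree 9 lie in $\bigoplus S_{\sigma'}A\ot S_\sigma(\Lambda^2B')$,
so they are $SL(C')$-invariant. By symmetry they are $SL(B')$-invariant, whence
$\sigma=(333)$. This proves (1).

\smallskip
{\em The case $F=D_C$.} The only term (a) of index $\le0$ is
$\Lambda^4A\ot H^0(\cO(h))$. It is irreducible, of degree 4 and index 0. The terms
(c) are $S_\tau B_2(-1,3-|\tau|)$. They satisfy $i_1+i_2\le|\tau|$, so they have
positive index.

\smallskip
{\em The case $F=D_B-D_C$.} There are no terms (c). The terms (b) are
$S_\sigma B_2(1,1-|\sigma|)$. For $|\sigma|\le1$ they cancel the terms (a), because
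restriction to $\Sigma$ is bijective on sections. The other terms (a) have index at
least 2. The other terms (b) have $|\sigma|\geq4$ and $i_2=2$. They have $i_1=1$,
except for $\sigma=(4,4)$, where $i_1=2$. So no index is negative, and index 0 occurs
exactly for $\sigma=(4)$ and $\sigma=(3,1)$. Bott's theorem gives the $B'$-weights
$(3,2,0)$ and $(2,2,1)$. With the previous case and the symmetry, this proves (3).

\smallskip
{\em The case $F=-D_B$: there is no term of index $1$ and degree $n\ge7$.}
Here $n=|\sigma|+s$, and the cohomological degree would be $n-1\ge6$. Resolve
$\Lambda^{2-s}W^\vee$ by the complex with terms
$\Lambda^{2-s-r}(B'\ot C')^\vee\ot S^rK^\vee$ in degrees $0\le r\le2-s$.

The terms (a) have cohomological degree $r$, or degree $8+r$ with $|\sigma|\ge10+r$.
Neither is possible. In a term (b) the bundle on the first factor is $S_yB_2(x)$,
with $y_1\le4+e$ and $x=1-2m-e\ge3+e$. So $i_1=0$, and the cohomological degree is at
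most $r+1+2\le5$.

The terms (c) form a complex which resolves
$$S_\tau B_2(-1,3-|\tau|)\ot\Lambda^{2-s}\bigl((B'\ot C')/J\bigr)^\vee,
\qquad\sigma=(4,\tau).$$
The bundle $((B'\ot C')/J)^\vee$ has factors ${B'}^\vee\ot C_2^\vee$ and $\cO(-1,1)$.
We would need $|\tau|+s=i_1+i_2\ge3$. Then $|\tau|\le4$, which excludes $i_2=2$. So
$i_1=2$, $i_2=1$ and $|\tau|+s=3$. Now $i_2=1$ forces $|\tau|=3$ and the factor
$\Lambda^2{B'}^\vee\ot S^2C_2^\vee$. But $S_\tau B_2(-1)$ has no $H^2$ for $|\tau|=3$.

\smallskip
{\em The case $F=-D_C$: the only term of negative index is a $3$-dimensional $H^1$ in
degree $0$.} Resolve $\Lambda^{4+s}W$ by the complex with terms
$\Lambda^{4+s-r}(B'\ot C')\ot S^rK$ in degrees $-r$. The terms (a) have cohomological
degree $8-r$ with $|\sigma|+r\ge8$, so their index is nonnegative. There are no terms (b).

Locally our resolution is homotopy equivalent to
$$\bigoplus_g\Lambda^{4+s-g}\bigl(C'(1,0)\bigr)\ot
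\Lambda^g\bigl[\kappa(E)\to\kappa\ot N\bigr].$$
Tensor the second factor with $\kappa^j(jE)$ and apply $R^3p_*$. We get
$\kappa^{j+g}\ot\det N$ times the sum of the Koszul complexes
$S^cN\to N\ot S^{c-1}N\to\cdots$, for $0\le c\le j+g-4$. They start in degree $-g$,
and they are exact for $c>0$. So the terms (c) are sums of copies of
$$S_\tau B_2(9+s-2j-3g,\ 5-j-g-|\tau|),\qquad j+g\ge4,$$
with index $(j+g-4)+|\tau|+s+1-i_1-i_2$.

If $i_2=2$, then $j+g+|\tau|\ge8$ and the index is positive. Otherwise a negative
index forces $i_1=2$, $\tau=\emptyset$, $s=0$ and $j+g=4$. The bundle is then
$\cO(1-g,1)$, so $g=4$ and $n=0$, as claimed.

\smallskip
By symmetry the last statement holds for $-D_B$ too. Consider
$$0\to\cO(-D_B)\to E_B^\vee\to{B'}^\vee\ot\cO\to0 .$$
We have $H^0(Y,E_B^\vee)=0$, because $\bar R_0=\CC$. So ${B'}^\vee$ cancels the only
term of negative index, and the complex of $E_B^\vee$ is a resolution. Assertion (2)
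now follows from the cases $F=-D_B$ and $F=\cO$.
\end{proof}

\begin{cor}\label{normal}
The ring $R$ is normal.
\end{cor}

\begin{proof}
We show that every irreducible submodule of $\bar R$ of positive degree lies in
$\fm\bar R$. If two entries of its level are zero, this follows from proposition
\ref{bott}(1). Otherwise we may assume that $\lambda_4,\mu_4\ge1$. Remove a box from
$\nu$ to get a partition $\eta$. Our module lies in the image of the contraction
$$C\ot(C^\vee\ot\cR)_{(\lambda,\mu,\eta)}\to\cR .$$
By \eqref{Q} and proposition \ref{HQ}(1), the second factor lifts to
$(A\ot B\ot\cR)_{(\lambda,\mu,\eta)}$. The coefficients of the lift have polynomial
type, so they lie in $\bar R$ by \eqref{poly}.
\end{proof}

\section{Low degrees, hooks and poles}

\begin{lem}\label{low}
An irreducible submodule of $I$ of degree $n\le6$ with $\lambda_4,\mu_4\ge1$ lies in
the ideal generated by $M_5$.
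\end{lem}

\begin{proof}
Write $X_i$ for the $C$-slices. Let $\mathrm D$ be the polarization of the determinant
of $4\times4$ matrices, and let $\Phi,\Psi$ be auxiliary matrices. We evaluate
polynomials on diagonal slices, which are points of $X$.

For $n=4$ the only type is $(1111,1111,4)$, and $\det X_i\notin I$. For $n=5$ we have
$\lambda=\mu=2111$, and the multiplicity space in $S$ is
$(S^2C\ot S^3C)\oplus S_{311}C$. The coefficient of $\Psi_{11}$ in
$\mathrm D(X_i\Psi X_j,X_r,X_r,X_r)$ shows that the first summand survives in $R$. The
second summand belongs to $M_5$.

Let $n=6$. We claim that the multiplicity spaces in $R$ contain the following modules:
$$
\begin{array}{c|l}
(\lambda,\mu)&GL(C)\text{-module}\\ \hline
(2211,2211)&S^2(S^2C)\ot S^2C\\
(3111,2211)&\Lambda^2(S^2C)\ot S^2C\\
(3111,3111)&(S_{22}C\ot S^2C)\oplus(S^3C\ot S^3C).
\end{array}
$$
Take $\mathrm D(X_i\Psi X_j,X_k\Phi X_l,X_r,X_r)$, and symmetrize or skew-symmetrize in
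the two $A$-indices and in the two $B$-indices of $\Psi,\Phi$. The coefficient of
$\Psi_{11}\Phi_{22}$ is $r^2\in S^2C$ times, respectively,
$$(ij)(kl)+(il)(jk),\qquad (ij)\wedge(kl)\pm(il)\wedge(jk),\qquad (ij)(kl)-(il)(jk).$$
The coefficient of $\Psi_{11}\Phi_{11}$ is zero. The summand $S^3C\ot S^3C$ is given by
the coefficient of $\Psi_{11}\Phi_{11}$ in $\mathrm D(X_i\Psi X_j\Phi X_k,X_r,X_r,X_r)$.
This proves the claim.

By the character table of $\mathfrak S_6$, the multiplicity space in $S$ exceeds the
module in the table by $S_{411}\oplus S_{321}\oplus S_{3111}$, and by a further
$S_{2211}$ in the last two rows. So $I_6$ is multiplicity free in these types. After
permuting the factors we may assume that $\nu\in\{411,321,3111\}$. It remains to see
that each such type occurs in $V\cdot M_5$.

Put $X_0=1$. Highest weight vectors for the three values of $\nu$ are
$$[X_1,X_2]\ot1,\qquad [X_1,X_2]\ot X_1+(\cdots)\ot1,\qquad
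\sum_{\rm cyclic}[X_1,X_2]\ot X_3+(\cdots)\ot1 .$$
Denote the matrix units by $e_{ij}$, and take $X_2=e_{13}$. Take $X_1=e_{11}+e_{24}$ in
the first two cases, and $X_1=e_{11}$, $X_3=e_{24}$ in the third. Then the term
$e_{13}\ot e_{22}$ occurs in the first case, and $e_{13}\ot e_{24}$ in the other two.
The terms obtained from these by exchanging row indices, column indices or both do not
occur. So all four symmetrizations are nonzero.
\end{proof}

We also need to control the functions on $X^0$ with a simple pole along the non-concise
tensors. By a {\bf hook} we mean a partition $(n-3,1,1,1)$.

\begin{lem}\label{hook}
No type in $\cR$ has $\mu=(\mu_1,1,1,-1)$.
\end{lem}

\begin{proof}
Such a type gives a section of $D_B-kD_A-mD_C$ on $\fM$, of $B'$-weight
$(\mu_1+1,2,2)$. Over the reduced schemes $\xi$, the section is a polynomial in the four
vectors $\beta_i\in{B'}^\vee$. By remark \ref{planes} it vanishes whenever two of them
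are proportional. So does each of its multihomogeneous components.

Take a highest weight vector, and normalize the first coordinate of each $\beta_i$ to
be 1. A component is then a quadratic form in the four signed $3\times3$ minors. These
minors have sum zero. The form vanishes at the six vectors $e_i-e_j$, so it is zero.
\end{proof}

Let $P_B\subset\cR/R$ be the sum of the types with $\mu_4=-1$, $\mu_3\ge1$ and
$\lambda,\nu$ polynomial. It is an $S$-submodule. Define $P_A$ in the same way.

\begin{lem}\label{pole}
$\Tor_2^S(P_B,\CC)$ contains no type of degree $n\geq7$ with $\mu_4=\nu_4=1$.
\end{lem}

\begin{proof}
Grade by the degree in the last $B$-slice. Let $P\subset P_B$ be the lowest piece, of
weight $-1$, and put $V'=A\ot B'\ot C$. Let $\mathfrak n\subset\mathfrak{gl}(B)$ be
spanned by the operators which lower this weight. Since $\mu_3-\mu_4\ge2$ in $P_B$, the
branching rule shows that $P_B$ agrees in weights $\le1$ with the coinduced module
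$P\ot\Sym\mathfrak n^\vee$. So the $\mathfrak n$-invariants of weight 1 in the Koszul
complex $\Lambda^\bullet V\ot P_B$ form the complex
$$\Lambda^2(A\ot C)\ot\Lambda^{\bullet-2}V'\ot P .$$
Its second homology is $\Lambda^2(A\ot C)\ot P/V'P$. We must therefore show that the
types of $P/V'P$ with $\nu_4\le1$ have degree 4.

We apply proposition \ref{bott}(3). The generators $v$ and its analogue belong to $P$,
but $u$ does not. In the free module $S'\ot S_{32}B'$, the components with three rows in
$B'$ are generated by the component $S_{321}B'$ of degree one. This follows from
\cite[Theorem 5.1.2]{We}, applied to the Grassmannian of rank 2 quotients of $B'$:
among the weights $(3,2\,|\,t)$, only $t=1$ gives a term of index 1. So it suffices to
show that the type
$$\bigl(2111,\ (3,2,1,-1),\ 2111\bigr)$$
of $\cR$ lies in $V\cdot v$.

This type has multiplicity at most one. Indeed, restrict to the open orbit of tensors
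$\sum\alpha_i\ot\beta_i\ot\gamma_i$. The multiplicity is then bounded by the dimension of
the $\mathfrak S_3$-invariants in the weight space $(1,1,1,2)$ of $S_{(3,2,1,-1)}\CC^4$.
That space is the sum of the $(1,1,1)$-weight spaces of the $GL_3$-modules $(2,2,-1)$,
$(2,1,0)$ and $(3,1,-1)$. These are the trivial representation, the standard one, and the
sum of the standard and the sign representations.

Finally, on the open orbit
$v=\det(\gamma)\sum_i g_i(\beta)\ot\alpha_i\ot\bigwedge_{j\ne i}\alpha_j$, with the $g_i$
not all zero. Multiply by $\sum\alpha_j\ot\beta_j\ot\gamma_j$, and wedge the new
$\alpha_j$ with the last factor. We obtain
$$\det(\alpha)\det(\gamma)\sum_i\pm\,\alpha_i\ot\bigl(g_i(\beta)\ot\beta_i\bigr)\ot\gamma_i .$$
Its Cartan component in $B$ is nonzero and has the required type.
\end{proof}

\section{The generators of the ideal}

We can now prove the result stated in the introduction.

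\medskip\noindent
{\bf Main Theorem.} {\em The ring $R$ is normal, and $I$ is minimally generated by
$M_5\oplus M_6\oplus M_9$. For $A,B,C$ of arbitrary dimensions, the ideal is generated by
these modules and the $5\times5$ minors of the flattenings.}

\begin{proof}
Normality is corollary \ref{normal}. Let $f$ run through an irreducible submodule of $I$,
of degree $n$ and type $(\lambda,\mu,\nu)$, which is not contained in $\fm I$. We show that
modulo $\fm I$ it lies in $M_5\oplus M_6\oplus M_9$. If two entries of the level are zero,
this is proposition \ref{bott}(1). By lemma \ref{low} we may otherwise assume $n\ge7$. Up to
permuting the factors, three cases remain, and we show that none of them occurs.

\smallskip
{\em Case 1: $\lambda_4\ge1$, $\mu_4=1$, $\nu_4=0$.}
We work in the format $4\times4\times3$. The highest weight vector has degree one in the last
$B$-slice. Separate the variables of this slice in the Koszul complex. Then the part of
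$\Tor_1^S(R,\CC)=I/\fm I$ of that weight sits in an exact sequence
$$\Tor_1^{S'}(M(E_B^\vee),\CC)\to(I/\fm I)_1\to A\ot C'\ot\Tor_0^{S'}(M(\cO),\CC).$$
The right hand term has degree 1. By proposition \ref{bott}(2), the left hand term has no type
of degree $\ge7$ with $\lambda_4\ge1$.

\smallskip
{\em Case 2: $\lambda_4,\mu_4\ge2$, $\nu_4=0$.}
We again work in the format $4\times4\times3$. At a general point
$\sum\alpha_i\ot\beta_i\ot\gamma_i$, the conormal space is spanned by the tensors
$\alpha_i^*\ot\beta_j^*\ot(\gamma_i\wedge\gamma_j)$ with $i\ne j$. So a conormal 1-form on $X'$
is the same as a section of $C'\ot(a_1+b_2-\rho_{12})$ on $X''$ which is proportional to the
standard section of $C'\ot c_{12}$. The latter vanishes only in codimension 2. Hence the
conormal forms are the sections on $X''$ of
$$a_1+b_2-\rho_{12}-c_{12}=(a_1+b_2+c_3+c_4)+D_A+D_B .$$

By proposition \ref{gen} we can write $df=\sum g_i\omega_i$ on $X'$. Here the $\omega_i$ are the
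conormal forms given by $\det A\ot\det B\ot A\ot B\ot S^2C'$, which have degree 5. Their
coefficients have polynomial type. So have the $g_i$, since $\lambda_4,\mu_4\ge2$. By
\eqref{poly} and normality, all these functions lie in $R$.

Lift them to $S$ and contract with the Euler vector field. This field is tangent to $X$, so each
$\omega_i$ contracts to an element of $I$. As $\deg g_i=n-5>0$, we obtain $nf\in\fm I$, a
contradiction.

\smallskip
{\em Case 3: $\lambda_4,\mu_4,\nu_4\ge1$.}
Suppose first that all three partitions are hooks. This type has multiplicity exactly one in
$S_n$ for every $n\ge6$, by the formula for the Kronecker product of two hooks (\cite{Re},
\cite{Ro}). So its highest weight vector is the one of degree 6 times a power of a variable.
Since $I$ is prime, it lies in $\fm I$.

So we may assume that $\nu$ is not a hook, and that it has the shortest fourth row among those of
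the three partitions which are not hooks. Remove a box from each of the two lowest rows of $\nu$
of length at least 2. We get a partition $\eta$ with $\eta_4\ge1$.

Put $T=A\ot B$, so that $S=\bigoplus_\pi S_\pi C\ot S_\pi T$. Let
$$w\in\Lambda^2C\ot\Lambda^2T\ot(S_\eta C\ot S_\eta T)$$
be the corresponding component of the Hessian of $f$. The map $f\mapsto w$ is adjoint to
multiplication. By Pieri's rule the image of this multiplication contains $S_\nu C\ot S_\nu T$.
Hence multiplying out $w$ gives a nonzero multiple of $f$.

From \eqref{Q} we get an exact sequence of bundles on $X^0$:
$$0\to S^2Q\to S^2T\ot\cO\to T\ot C^\vee\ot\cO\to\Lambda^2C^\vee\ot\cO .$$
Let $\bar w\in\Lambda^2C\ot T\ot C^\vee\ot R$ be obtained from $w$ by applying $T\to C^\vee$ to
one factor. Contracting $\Lambda^2C$ with $C^\vee$ turns $\bar w$ into a Koszul cycle
$\zeta\in V\ot R$. Up to a nonzero scalar, $\zeta$ represents the class of $f$ in
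$\Tor_1^S(R,\CC)$.

The image of $w$ in $\Lambda^2C\ot\Lambda^2C^\vee\ot S$ consists of polarizations of $f$ by
$\mathfrak{gl}(C)$, so it vanishes on $X$. By proposition \ref{HQ}(2), applied in the type
$(\lambda,\mu,\eta)$, the element $\bar w$ lifts equivariantly to
$$z\in\Lambda^2C\ot S^2T\ot\cR\subset\Lambda^2V\ot\cR .$$
The Koszul boundary of $z$ is $\zeta$, up to a nonzero scalar.

The coefficients of $z$ have types $(\tilde\lambda,\tilde\mu,\eta)$, where $\tilde\lambda$ and
$\tilde\mu$ are obtained by removing two boxes from $\lambda$ and $\mu$. If they are all
polynomial, they lie in $R$, and $f\in\fm I$.

Suppose instead that, say, some $\tilde\mu$ is not polynomial. Then $\mu_4=1$ and
$\tilde\mu=(\mu_1,\mu_2,\mu_3,-1)$. By lemma \ref{hook}, $\mu$ is not a hook. Our choice of $\nu$
then gives $\nu_4=\eta_4=1$. By proposition \ref{bott}(4), with $C$ in the role of $A$, no
coefficient has both $\tilde\lambda$ and $\tilde\mu$ non-polynomial. So the coefficients lie in
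the preimage $R^+\subset\cR$ of $P_A\oplus P_B$.

The class of $f$ thus dies in $\Tor_1^S(R^+,\CC)$. It therefore comes from
$\Tor_2^S(P_A\oplus P_B,\CC)$. More precisely it comes from the polar parts of $z$, and these are
present only in a direction whose fourth row has length 1. By lemma \ref{pole} their classes are
zero. So $f\in\fm I$, a contradiction.

\smallskip
Hence $M_5,M_6,M_9$ generate $I$. Every type in the ideal generated by $M_5$ has at least two
partitions with four rows. Every type in the ideal generated by $M_6$ has at least one. So the
generators are minimal.

In arbitrary dimensions, the $5\times5$ minors of the flattenings generate the sum of all types in
which some partition has more than four rows. The multiplicities of the other types, both in $I$
and in the ideal of $M_5,M_6,M_9$, do not depend on the dimensions (cf.\ \cite{LM}). This proves
the last assertion.
\end{proof}

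\begin{rem}
Together with the theorem of \cite{JJ2} on the normalization, corollary \ref{normal} shows that
$\sigma_4(\PP^3\times\PP^3\times\PP^3)$ is arithmetically Gorenstein and has rational
singularities. Together with \cite{DK}, the Main Theorem gives generators for the prime ideal of
the four-state general Markov model on every trivalent tree.
\end{rem}

\end{document}
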